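\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GE}{GE}
\DeclareMathOperator{\std}{Std}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\title[Improved exponents for minimal surfaces]{Improved fluctuation exponents for minimal surfaces in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $d$-dimensional harmonic minimal surface in a $(d+n)$-dimensional smoothed white noise environment, on a box of side $L$. Dembin, Elboim, Hadas and Peled bounded its height by $L^{(4-d)/4}$ for $d\le3$, and placed it between $(\log\log L)^{1/(4+n)}$ and $\log L$ for $d=4$. For $d\le 3$ and every $n$ we lower the height exponent $(4-d)/4$ and the energy exponent $d/2$ by a positive amount. We show that, as $n\to\infty$, the energy exponent tends to $(d-1)/2$, and the height exponent tends to $1/2$ for $d=1$ and to $0$ for $d=3$. For $d=4$ we prove that the typical height lies between $(\log L)^{1/(4+n)}$ and $(\log L)^{1/4}$.
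\end{abstract}

\maketitle

\section{Introduction}

An elastic surface in a random medium bends in order to visit favorable regions. The first rigorous bounds on the resulting roughness in general dimension and codimension are due to Dembin, Elboim, Hadas and Peled~\cite{DEHP}. In this paper we improve their height bounds in all the dimensions $d\le4$ in which the surface is rough.

\subsection{The model}
Let $d,n\ge1$ and $\lambda>0$. Fix a Lipschitz function $b:\R^n\to[0,\infty)$, supported in the unit ball, with $\int b^2=1$. Given independent white noises $(W_v)_{v\in\Z^d}$ on $\R^n$, let $\eta$ be the continuous version of
\[
\eta_{v,t}:=W_v(b(\cdot-t)).
\]
This is the disorder $\eta^{\rm white}$ of~\cite{DEHP}. Put $\Lambda_L:=\{-L,\dots,L\}^d$. Among all $\varphi:\Z^d\to\R^n$ vanishing outside $\Lambda_L$, the energy
\[
\frac12\sum_{u\sim v}\|\varphi_u-\varphi_v\|^2+\lambda\sum_{v\in\Lambda_L}\eta_{v,\varphi_v}
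\]
has an almost surely unique minimizer~\cite[Section 5]{DEHP}. We call it $\varphi^L$ and denote its energy by $\GE^L$.

\subsection{Main results}

\subsubsection{Dimensions $d\le3$}
Theorem 1.2 of~\cite{DEHP} bounds the heights by $L^{(4-d)/4}$, and Gaussian concentration bounds the energy fluctuations by $L^{d/2}$. Our first result improves both exponents.

\begin{theorem}[Localization, $d\le3$]\label{thm:low}
For $d\in\{1,2,3\}$ there are numbers $(\xi_{d,n})_{n\ge1}$, not depending on $b$ or $\lambda$, with
\[
\xi_{d,n}<\frac{4-d}4\quad\text{for all }n,\qquad \lim_{n\to\infty}\xi_{d,n}=\frac{3-d}4,
\]
for which the following holds. Put $\chi_{d,n}:=2\xi_{d,n}+d-2<d/2$. There is $C=C(d,n,\lambda)$ such that for all $L,t\ge1$,
\[
\P\Big(\max_v\|\varphi^L_v\|\ge CtL^{\xi_{d,n}}\Big)\le Ce^{-t},\qquad
\P\Big(|\GE^L-\E\GE^L|\ge CtL^{\chi_{d,n}}\Big)\le Ce^{-t}.
\]
\end{theorem}

Define the exponents
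\[
\xi(d,n):=\limsup_{L\to\infty}\frac{\log\E\max_v\|\varphi^L_v\|}{\log L},\qquad
\chi(d,n):=\limsup_{L\to\infty}\frac{\log\std(\GE^L)}{\log L}.
\]
By~\cite[Theorems 1.3 and 1.12]{DEHP}, we have $\xi(1,n)\ge\frac12$, $\xi(3,n)\ge\frac1{4+n}$ and $\chi(d,n)\ge\frac{d-1}2$, even with $\liminf$ in place of $\limsup$. Theorem~\ref{thm:low} matches these bounds for large $n$.

\begin{cor}[Large codimension]\label{cor:limit}
As $n\to\infty$,
\[
\xi(1,n)\to\tfrac12,\qquad \xi(3,n)\to0,\qquad \chi(d,n)\to\tfrac{d-1}2\quad(d=1,2,3).
\]
\end{cor}

The limit of $\xi$ is asked for in~\cite[Section 7.1]{DEHP}. For $d=2$ we obtain only $\limsup_n\xi(2,n)\le\frac14$.

\subsubsection{The critical dimension}
For $d=4$, the bounds of~\cite{DEHP} are $(\log\log L)^{1/(4+n)}$ from below and $\log L$ from above. We improve both.

\begin{theorem}[Localization, $d=4$]\label{thm:up}
There is a universal $C$ such that for $d=4$ and $L\ge2$,
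\[
\frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}\E\|\varphi^L_v\|^2\le C\lambda\sqrt{n\log L}.
\]
\end{theorem}

\begin{theorem}[Delocalization, $d=4$]\label{thm:down}
There is $C=C(n,b)$ such that for $d=4$, $L\ge2$ and $h\ge1$,
\[
\frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}\P\big(\|\varphi^L_v\|\le h\big)\le C\Big(\frac{h^{4+n}}{\lambda^2\log L}\Big)^{1/8}+\frac C{\sqrt L}.
\]
\end{theorem}

Thus, with high probability, most vertices have height of order at least $(\log L)^{1/(4+n)}$ and at most $(\log L)^{1/4}$. This proves that the height is polylogarithmic, which is another problem of~\cite[Section 7.1]{DEHP}. Table~\ref{tab} summarizes the case $n=1$.

\begin{table}[h]
\begin{tabular}{lccc}
\toprule
& \cite{DEHP} & This paper & Predicted\\
\midrule
$d=1$, upper bound & $L^{3/4}$ & $L^{3/4-\varepsilon}$ & $L^{2/3}$\\
$d=2$, upper bound & $L^{1/2}$ & $L^{1/2-\varepsilon}$ & $L^{0.41}$\\
$d=3$, upper bound & $L^{1/4}$ & $L^{1/4-\varepsilon}$ & $L^{0.22}$\\
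$d=4$, upper bound & $\log L$ & $(\log L)^{0.25}$ & $(\log L)^{0.2083}$\\
$d=4$, lower bound & $(\log\log L)^{0.2}$ & $(\log L)^{0.2}$ & $(\log L)^{0.2083}$\\
\bottomrule
\end{tabular}
\caption{Typical heights for $n=1$. The predictions, mostly approximate, are those collected in~\cite{DEHP}.}\label{tab}
\end{table}

\subsection{Background and comparison with previous work}

\subsubsection{Surfaces}
The exponents are known when the disorder is fractional Brownian and $d\neq4$~\cite{DEP}, but that is a different universality class. For short-range disorder, Su~\cite{Su} shows that the variance per site of the ground energy tends to zero, including when $d=4$. That paper also records an announcement by Fischer, Olzhabayev and Wagner of superconcentration for $d+n\in\{3,4\}$. We have not seen the announced work and cannot compare rates. We know of no earlier improvement of the height exponents of~\cite{DEHP} for $d\ge2$.

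\subsubsection{Curves}
The case $d=1$ is related to first-passage percolation. A power saving in the variance was obtained for rotationally invariant planar models by Basu, Sidoravicius and Sly~\cite{BSS}, and in all dimensions by Armstrong and Bou-Rabee~\cite{AB}. For $d=1$ and fixed $n$, Theorem~\ref{thm:low} is an analogue of their results. Like them we induct on the scale, but our gain at each scale comes from a different mechanism. The elastic polymer in the mean-field limit of large codimension is treated by Ben Arous and Kivimae~\cite{BK}. In Corollary~\ref{cor:limit} the limit $L\to\infty$ is taken first.

\subsubsection{Methods}
From~\cite{DEHP} we take the identity for a simultaneous shift of surface and disorder, and the idea that a flat surface can be moved cheaply into fresh disorder. Our other main input is the Gaussian convexity theorem of Chen~\cite{Chen}, whose positive-parameter case goes back to Auffinger and Chen~\cite{AC}. The proof of Theorem~\ref{thm:down} is in the spirit of the Schwartz--Soffer inequality~\cite{SS}. The polynomial filters in the appendix are of the kind used for finite-range decompositions~\cite{Bau}.

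\subsection{Reader's guide}
Section~\ref{sec:tools} develops the basic inequalities and outlines the arguments. Section~\ref{sec:loc} proves Theorems~\ref{thm:up} and~\ref{thm:low}, and Section~\ref{sec:deloc} proves Theorem~\ref{thm:down}. Section~\ref{sec:open} lists what remains open.

\section{Tilted measures, first consequences and overview of the proofs}\label{sec:tools}

\subsection{Notation}
A \emph{cube of side $r$} is a set $Q=x+\{1,\dots,r-1\}^d$. Put $\overline Q:=x+\{0,\dots,r\}^d$ and $\partial Q:=\overline Q\setminus Q$. Let $A$ be minus the Dirichlet Laplacian of $Q$, so that $(s,As)=\|\nabla s\|^2$ for $s$ supported in $Q$. We write each $\varphi:\overline Q\to\R^n$ as $\varphi=\psi+g$, where $g$ is harmonic in $Q$ and $\psi$ vanishes on $\partial Q$. Then $\|\nabla\varphi\|^2=(\psi,A\psi)+\|\nabla g\|^2$, where the sums are over edges meeting $Q$.

It is convenient to maximize, and to let the boundary values vary. A \emph{model on $Q$} is a random variable
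\begin{equation}\label{eq:model}
F=\max_{\varphi:\overline Q\to\R^n}\Big[-\lambda\sum_{v\in Q}\eta_{v,\varphi_v}-\tfrac12\|\nabla\varphi\|^2+a(\varphi|_{\partial Q})\Big].
\end{equation}
Here $a\not\equiv-\infty$ is deterministic, upper semicontinuous, and bounded above by $C-c\|\cdot\|^2$ for some $C,c>0$. Since $\eta$ is continuous and grows sublinearly, the maximum is attained. We write $\varphi$ for any measurable choice of maximizer. For example, $-\GE^L$ is a model on a cube of side $2L+2$.

For a closed set $\Pi$ on which the bracket is not identically $-\infty$, let $F^\Pi$ be the maximum over $\Pi$. We use two closure properties.
\begin{enumerate}
\item Let $Q'\subset Q$ be a cube, and suppose that the constraints defining $\Pi$ involve no site of $Q'$. Conditionally on the disorder outside $Q'$, the variable $F^\Pi$ is a model on $Q'$. To see this, maximize first over the heights outside $\overline{Q'}$.
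\item Subtracting a deterministic harmonic function from all surfaces turns a model into another model with the same law. The disorder is shifted, and the cross term in the elastic energy is absorbed into $a$.
\end{enumerate}

For $\beta\in\R$ define
\[
\Gamma_F(\beta):=\log\E e^{\beta(F-\E F)},\qquad d\P_\beta:=\frac{e^{\beta F}}{\E e^{\beta F}}\,d\P .
\]
For a symmetric operator $0\preceq B\prec A$, let $F_B$ be obtained by adding $\frac12(\psi,B\psi)$ to the bracket in~\eqref{eq:model}. Put
\[
\Psi(B,\beta):=\beta^{-1}\log\E e^{\beta F_B},\qquad\Psi(B,0):=\E F_B.
\]

\subsection{Convexity and shifts}

\begin{lemma}[Convexity]\label{lem:convex}
The function $\Gamma_F(\beta)/\beta^2$ is non-decreasing on $\R\setminus\{0\}$. The function $\Psi(B,\beta)$ is jointly convex in $B$ and $\beta\ge0$.
\end{lemma}

\begin{proof}
The variable $F_B$ is an increasing limit of maxima over finite sets of surfaces, which can be chosen independently of $B$ and $\eta$. So we may assume $F_B=f(B,Z)$, where $Z$ is a finite standard Gaussian vector and $f$ is jointly convex and Lipschitz.

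Chen's theorem~\cite[Theorem 1]{Chen} states that $\beta^{-1}\log\E e^{\beta f(Z)}$ is convex on $\R$ for convex $f$ with finite exponential moments. This is the first claim, because $\Gamma_F(\beta)/\beta^2=(\Psi(0,\beta)-\Psi(0,0))/\beta$. For the second, the Bou\'e--Dupuis formula~\cite[Lemma 1]{Chen} gives, for $\beta\ge0$,
\[
\Psi(B,\beta)=\sup_u\E\Big[f\Big(B,\,Y_1+\beta\int_0^1u_t\,dt\Big)-\frac\beta2\int_0^1\|u_t\|^2dt\Big].
\]
Here $Y$ is a Brownian motion and $u$ ranges over square-integrable progressively measurable processes. For each $u$ the expectation is convex in $(B,\beta)$.
\end{proof}

For $s$ supported in $Q$ put $\eta^s_{v,t}:=\eta_{v,t-s_v}$. This has the law of $\eta$. As in~\cite[Proposition 2.1]{DEHP}, the surface $\varphi+s$ collects in $\eta^s$ the same potential energy as $\varphi$ does in $\eta$. Hence
\begin{equation}\label{eq:shift}
F(\eta^s)\ge F(\eta)-(\nabla\varphi,\nabla s)-\tfrac12\|\nabla s\|^2 .
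\end{equation}

\begin{lemma}[Shifts]\label{lem:shift}
Let $\beta>0$. For $s$ supported in $Q$ and $0\preceq B\preceq B'\prec A$,
\begin{gather}
\E_\beta\, e^{(\nabla\varphi,\nabla s)}\le e^{\|\nabla s\|^2/(2\beta)},\label{eq:subg}\\
\Psi(B',\beta)\le\Psi(B,\beta)+\frac1{2\beta}\log\frac{\det(A-B)}{\det(A-B')}.\label{eq:det}
\end{gather}
\end{lemma}

\begin{proof}
For~\eqref{eq:subg}, apply~\eqref{eq:shift} to $-s/\beta$, multiply by $\beta$, exponentiate and take expectations.

For~\eqref{eq:det}, let $\psi+g$ be a maximizer for $F_{B'}$. Then
\[
F_B(\eta^s)\ge F_{B'}(\eta)+\tfrac12(\psi,(A-B')\psi)-\tfrac12(\psi+s,(A-B)(\psi+s)).
\]
Let $s$ be an independent centered Gaussian vector with covariance $\beta^{-1}[(A-B')^{-1}-(A-B)^{-1}]$. The convolution formula for Gaussians gives
\[
\E_se^{-\frac\beta2(\psi+s,(A-B)(\psi+s))}=\Big(\frac{\det(A-B')}{\det(A-B)}\Big)^{1/2}e^{-\frac\beta2(\psi,(A-B')\psi)}.
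\]
Now exponentiate the previous inequality and average over $s$ and $\eta$.
\end{proof}

\subsection{Restricting and averaging}
Let $\beta>0$, and suppose that $\P_\beta(\varphi\in\Pi_1\cup\dots\cup\Pi_N)\ge\frac12$. Then $\E e^{\beta F}\le2\sum_l\E e^{\beta F^{\Pi_l}}$. Since $F^{\Pi_l}\le F$, it follows that
\begin{equation}\label{eq:restrict}
\Gamma_F(\beta)\le\log(2N)+\max_l\big(\log\E e^{\beta F^{\Pi_l}}-\beta\E F\big)\le\log(2N)+\max_l\Gamma_{F^{\Pi_l}}(\beta).
\end{equation}

Let $\E_D$ denote averaging over the disorder at the sites of $D$. For a given variable $X$ and a given $\beta$, put
\[
\cost(D):=\operatorname{ess\,sup}\ \log\E_De^{\beta(X-\E_DX)}.
\]
Thus $\E e^{\beta X}\le e^{\cost(D)}\E e^{\beta\E_DX}$. The cost is subadditive over disjoint sets. Indeed, write
\[
X-\E_{D\cup D'}X=(X-\E_DX)+\E_D(X-\E_{D'}X),
\]
integrate over $D$ first, and apply Jensen's inequality to the second term. For $X=F^\Pi$ or $X=F_B$, Gaussian concentration gives
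\begin{equation}\label{eq:trivial}
\cost(D)\le\beta^2\lambda^2|D|/2 .
\end{equation}

\subsection{Overview of the proofs}
The slope of $\Psi$ in $\beta$ lies between $0$ and $\lambda^2|Q|/2$. Lemmas~\ref{lem:convex} and~\ref{lem:shift} imply that each fluctuating mode of the surface forces this slope to increase by a definite amount. Adding these increases over all modes proves Theorem~\ref{thm:up}.

For Theorem~\ref{thm:low} we bound $\Gamma_F$ by induction on the scale. Suppose the induction step fails. Then the slope is almost constant on a long interval, so one component of the surface is almost flat under $\P_\beta$. For large $n$ this happens even without constancy, because the components share the increase of the slope. But a flat surface can be shifted, cell by cell, into independent disorder. The untilted system can therefore imitate the tilted one at little expense, and this is a contradiction. We allow an arbitrary function $a$ in~\eqref{eq:model} so that the induction hypothesis applies to sub-cubes, whose boundary values are random.

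For Theorem~\ref{thm:down} we show that a localized surface would respond more strongly to the disorder than Bessel's inequality allows.

\section{Localization}\label{sec:loc}

\subsection{Localization when $d=4$}
Let $F=-\GE^L$ and $Q=\Lambda_L$. Let $(\phi_l,\mu_l)$ be an orthonormal eigenbasis of $A$ on $\R^n$-valued functions.

\begin{prop}\label{prop:HS}
In every dimension, the numbers $y_l:=\mu_l\,\E(\varphi^L,\phi_l)^2$ satisfy
\[
\sum_ly_l^2\le16\lambda^2|\Lambda_L|.
\]
\end{prop}

\begin{proof}
Put $\beta_l:=4/y_l\in(0,\infty]$. Define $B(\beta)\phi_l:=\frac12\min\{\beta/\beta_l,1\}\mu_l\phi_l$ and $f(\beta):=\Psi(B(\beta),\beta)$. By Lemma~\ref{lem:convex}, $f$ is convex between consecutive points $\beta_l$.

For small $\beta$, Jensen's inequality and the competitor $\varphi^L$ give
\[
f(\beta)\ge\E F_{B(\beta)}\ge f(0)+\beta\sum_l\frac{y_l}{4\beta_l}.
\]
Hence $f'(0+)\ge\frac1{16}\sum_l y_l^2$.

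Suppose that exactly $m$ of the $\beta_l$ equal $\beta_*<\infty$. Continue $B$ affinely from the left of $\beta_*$, and let $\tilde f$ be the corresponding function. It is convex near $\beta_*$. By~\eqref{eq:det}, for small $\varepsilon>0$,
\[
f(\beta_*+\varepsilon)\ge\tilde f(\beta_*+\varepsilon)+\frac m{2(\beta_*+\varepsilon)}\log\Big(1-\frac\varepsilon{\beta_*}\Big).
\]
So $f'$ drops by at most $m/(2\beta_*^2)$ at $\beta_*$. The drops add up to at most $\frac1{32}\sum_l y_l^2$.

For large $\beta$ the operator $B(\beta)$ is constant, and~\eqref{eq:trivial} gives $f'\le\lambda^2|\Lambda_L|/2$. Therefore $(\frac1{16}-\frac1{32})\sum_l y_l^2\le\lambda^2|\Lambda_L|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
Let $r=2L+2$. For each component, the eigenvalues are comparable to $|p|^2/r^2$ with $p\in\{1,\dots,r-1\}^4$. Hence $\sum_l\mu_l^{-2}\le Cn|\Lambda_L|\log L$. Apply the Cauchy--Schwarz inequality to $\sum_v\E\|\varphi_v^L\|^2=\sum_ly_l/\mu_l$.
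\end{proof}

\subsection{Localization when $d\le3$}
Let $K$ be large and put $\kappa:=K^{-1/3}$. We treat two choices of the parameters $\alpha$ and $k$ together:
\begin{itemize}
\item[(I)] $\alpha=2\kappa$ and $k=1$;
\item[(II)] $\alpha\in(0,1)$ is fixed and $k=\lfloor K^{\log K}\rfloor\le n$.
\end{itemize}
Until the end of Section~\ref{sec:loc}, the constants $C,c$ depend only on $d$ and, in case (II), on $\alpha$. The notation $o(\cdot)$ refers to $K\to\infty$. We select any $k$ of the $n$ components, and let $\|\cdot\|_\infty$ be the maximum over sites and selected components.

Put $C_0:=(1+\lambda)K^{2\log K}$ and $\nu:=(4-d-\alpha)/4\ge c$. Define an energy scale and a height scale by
\[
\sigma(r,H):=C_0\,r^{(d-\alpha)/2}H^\kappa,\qquad h(r,H):=\big(r^{2-d}\sigma(r,H)\big)^{1/2}=C_0^{1/2}r^\nu H^{\kappa/2}.
\]
Call $(r,H)$ \emph{admissible} if $H\ge Kh(r,H)$. This implies $H\ge1$, and it is preserved when $r$ decreases or $H$ increases. An \emph{$H$-model} is a model with $a(\tau)=-\infty$ whenever $\|\tau\|_\infty>H$. A number is \emph{dyadic} if it is a power of two.

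\begin{prop}\label{prop:main}
Let $K\ge C$. If $r$ is dyadic, $(r,H)$ is admissible and $F$ is an $H$-model on a cube of side $r$, then
\begin{equation}\label{eq:IH}
\Gamma_F(\beta)\le\beta^2\sigma(r,H)^2\qquad\text{for all real }\beta\le K/\sigma(r,H).
\end{equation}
\end{prop}

By Lemma~\ref{lem:convex} it suffices to prove~\eqref{eq:IH} at $\beta=K/\sigma(r,H)$. For $r\le K^{\log K}$ it follows from~\eqref{eq:trivial}. We proceed by induction, under the following standing assumptions:
\begin{itemize}
\item $r\ge2$ is an integer, and the proposition holds for all dyadic sides less than $r$;
\item $(r,H)$ is admissible, and $F$ is an $H$-model on a cube $Q$ of side $r$.
\end{itemize}
We abbreviate $\sigma:=\sigma(r,H)$ and $h:=h(r,H)$.

\subsubsection{Regularity under the tilted measure}
Let $2^J\le r<2^{J+1}$. Lemma~\ref{lem:filter} provides operators $P_j=f_j(A)^2$, $0\le j\le J$, which smooth on the scale $2^j$. Here $P_0=I$, and we set $P_{J+1}:=0$.

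\begin{lemma}\label{lem:reg}
Let $\beta\ge1/\sigma$. Then $\P_\beta(\|\varphi\|_\infty>tH)\le2e^{-t}$ for $t\ge2$. Moreover, with $\P_\beta$-probability at least $0.9$, for all $j\le J$,
\begin{equation}\label{eq:reg}
\|\varphi\|_\infty\le2H,\qquad\|\psi\|_\infty\le Kh,\qquad\|\psi-P_j\psi\|_\infty\le Ch(2^j,H)\sqrt{\log(2kr/2^j)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\psi=\sum_{j\le J}\psi_j$ with $\psi_j:=(P_j-P_{j+1})\psi$. Each component of $\psi_j(x)$ has the form $(\nabla\varphi^i,\nabla s_{j,x})$, with $s_{j,x}$ as in Lemma~\ref{lem:filter}. Fix $T\subset Q$ of $\ell^\infty$-diameter at most $2^j$, and let $Y$ be the maximum of $|\psi^i_j(x)|$ over $x\in T$ and selected $i$.

Consider any model whose cube contains the supports of the $s_{j,x}$, $x\in T$. By~\eqref{eq:subg}, Lemma~\ref{lem:filter} and Dudley's chaining bound, its tilted measures satisfy
\begin{equation}\label{eq:dudley}
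\P_{\beta'}\Big(Y>u\sqrt{2^{j(2-d)}/\beta'}\Big)\le Cke^{-cu^2}\qquad(\beta',u>0).
\end{equation}
We claim that for every $H'\ge H$,
\begin{equation}\label{eq:claim}
\P_\beta\big(Y>u\,h(2^j,H'),\ \|\varphi\|_\infty\le H'\big)\le Cke^{-cu^2}.
\end{equation}
Put $\ell:=2^{j+4}$ and $\beta':=1/\sigma(\ell,H')$. If $\beta'\le\beta$, the claim follows from~\eqref{eq:dudley} for $F$ and $\beta$.

Otherwise $\ell<r$, and there is a cube $Q'\subset Q$ of side $\ell$ containing the supports. Let $F'\le F$ be the maximum subject to $\|\varphi\|_\infty\le H'$ on $\partial Q'$. Conditionally on the disorder outside $Q'$, it is an $H'$-model. On the event $E$ in~\eqref{eq:claim}, we have $F=F'$ and $\varphi$ is a maximizer for $F'$. Since $|2\beta-\beta'|\le\beta'$, the Cauchy--Schwarz inequality, \eqref{eq:dudley} and the induction hypothesis give
\begin{align*}
\E_{Q'}[e^{\beta F}\one_E]&\le\big(\E_{Q'}[e^{\beta'F'}\one_E]\big)^{1/2}\big(\E_{Q'}e^{(2\beta-\beta')F'}\big)^{1/2}\\
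&\le Cke^{-cu^2}e^{\beta\E_{Q'}F'}\le Cke^{-cu^2}\,\E_{Q'}e^{\beta F}.
\end{align*}
Taking expectations proves~\eqref{eq:claim}.

Cover $Q$ by $C2^{d(J-j)}$ sets $T$ and take a union bound. For $t\ge1$, outside an event of $\P_\beta$-probability $e^{-t}$, the bound $\|\varphi\|_\infty\le H'$ implies
\begin{equation}\label{eq:scales}
\|\psi_j\|_\infty\le Ch(2^j,H')\sqrt{t+\log k+J-j}\qquad\text{for all }j.
\end{equation}
As $\nu\ge c$, summing over $j$ gives $\|\psi\|_\infty\le Ch(r,H')\sqrt{t+\log k}$.

Take $H'=2^mH$ and $t=2^m$, with $m\ge2$. The last bound is then at most $C2^mh\log K$. On the other hand, $\|g\|_\infty\le H$, so $\|\varphi\|_\infty>2^{m-1}H$ forces $\|\psi\|_\infty\ge2^{m-2}Kh$. These are incompatible for large $K$. Hence
\[
\P_\beta\big(2^{m-1}H<\|\varphi\|_\infty\le2^mH\big)\le e^{-2^m}.
\]
This proves the first assertion and gives $\P_\beta(\|\varphi\|_\infty>2H)<0.02$. Summing~\eqref{eq:scales} with $H'=2H$ and $t=4$ gives the rest of~\eqref{eq:reg}.
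\end{proof}

\subsubsection{Tilings}
A \emph{tiling} divides the solid cube spanned by $\overline Q$ into cubes with integer vertices. Its \emph{skeleton} is the set of sites on the boundaries of the tiles.

Consider a tile of dyadic side $\ell<r$. Suppose that $\Pi$ puts no constraint on its interior, and that on its boundary $\Pi$ forces $\varphi$ to be within $H'$ of a fixed harmonic function, in the norm $\|\cdot\|_\infty$. If $(\ell,H')$ is admissible and $0<\beta\le K/\sigma(\ell,H')$, then for $X=F^\Pi$ the tile contributes at most
\begin{equation}\label{eq:tile}
(1+K^{-2})\,\beta^2\sigma(\ell,H')^2
\end{equation}
to the cost. Indeed, its interior costs at most $\beta^2\sigma(\ell,H')^2$, by the two closure properties and the induction hypothesis. Its $O(\ell^{d-1})$ boundary sites are covered by~\eqref{eq:trivial}, because $\alpha<1$ and $C_0$ is large.

\begin{cor}\label{cor:any}
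Whether or not $r$ is dyadic, $\Gamma_F(4/\sigma)\le C$.
\end{cor}

\begin{proof}
Tile $Q$ with dyadic sides less than $r$, using at most $C(r/\ell)^{d-1}$ tiles of each side $\ell$. Impose $\|\varphi\|_\infty\le2H$ on the skeleton. By Lemma~\ref{lem:reg}, \eqref{eq:restrict} and~\eqref{eq:tile},
\[
\Gamma_F(4/\sigma)\le\log2+C\sum_\ell(\ell/r)^{1-\alpha}\le C.\qedhere
\]
\end{proof}

For the induction step, let $r>K^{\log K}$ be dyadic, and put $\beta:=K/\sigma$ and $M:=H/h$. We must show that $\Gamma_F(\beta)\le K^2$.

\subsubsection{The induction step when $M\ge e^{\sqrt K}$}
Here the gain comes from fixing the harmonic part. Let $m$ be the dyadic number in $(M^\kappa/2,M^\kappa]$. If $m\ge r$, then $\sigma^2\ge C_0^2r^d$ and~\eqref{eq:trivial} suffices. Otherwise, tile $Q$ by $m^d$ cubes of side $r/m$, and put $\beta':=K/\sigma(r/m,2H)\ge\beta$.

Apply Lemma~\ref{lem:entropy} with accuracy $h$ to each selected component of $g$. This gives a family of at most $\exp(Ckm^{d-1}\log^dM)$ harmonic functions. On the event~\eqref{eq:reg} for $\P_{\beta'}$, some $g_0$ in this family satisfies $\|\varphi-g_0\|_\infty\le2Kh$ on all the tiles that do not meet $\partial Q$. Impose this on the boundaries of those tiles, and impose $\|\varphi\|_\infty\le2H$ on the whole skeleton.

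The pair $(r/m,2Kh)$ is admissible. By~\eqref{eq:tile}, at the parameter $\beta'$ each inner tile costs at most $2K^2(K/M)^{2\kappa}\le2K^2/m$. Each of the $Cm^{d-1}$ other tiles costs at most $2K^2$. So~\eqref{eq:restrict} gives $\Gamma_F(\beta')\le CkK^2m^{d-1}\log^dM$, and Lemma~\ref{lem:convex} yields
\[
\Gamma_F(\beta)\le4^\kappa m^{\alpha-d}\,\Gamma_F(\beta')\le CkK^2M^{-\kappa(1-\alpha)}\log^dM\le K^2.
\]
The last inequality holds for large $K$, since $\kappa\log M\ge(\log M)^{1/3}$ and $\log k\le4(\log\log M)^2$.

\subsubsection{The induction step when $M\le e^{\sqrt K}$}
Assume that $\Gamma_F(\beta)>K^2$. We shall deduce that $\Gamma_F(\beta)=o(K^2)$, a contradiction.

Put $\Theta:=K^\alpha\log K$. In case (I) we have $\Theta\le2\log K$. We fix the following scales.
\begin{itemize}
\item \emph{Cells} have side $\ell:=r/m$, where $m$ is the least dyadic number with $\beta\sigma(\ell,2H)\le1$. Then $m^d\asymp K^2m^\alpha$, $m^\alpha\le\Theta^C$ and $h(\ell,H)^2\ell^{d-2}\asymp1/\beta$.
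\item $\delta$ is the largest dyadic number with $\delta^{1-\alpha}m^\alpha\le1/\log K$. Then $\delta\ge\Theta^{-C}$ and
\begin{equation}\label{eq:small}
\delta m^d\le\delta^{1-\alpha}m^d=o(K^2).
\end{equation}
\item The \emph{tube width} is $w:=\delta^3h(\ell,H)$.
\item $\ell_0=2^j\le\ell$ is the largest scale at which the last bound in~\eqref{eq:reg} is at most $w/4$. Then $\ell_0\ge\Theta^{-C}\ell$.
\item \emph{Blocks} have side $\ell_1:=r/m_1$, where $m_1$ is dyadic and $m_1^d\asymp K^2/\log^2K$. Then $\ell\le\ell_1\le\Theta^C\ell$.
\item $R$ is the closed cube concentric with $Q$ at distance $r/m_2$ from $\partial Q$, where $m_2\asymp\log K$ is dyadic. It is a union of blocks.
\end{itemize}
All the ratios above are at most $K^C$, whereas $r,h\ge K^{\log K}$. So all these lengths, and also $\delta\ell$, are integers, and $w\ge1$.

\medskip\noindent\emph{Step 1: one component has little energy on scales above $\ell_0$.}
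Put $u:=f_j(A)\psi$. We show that, for any prescribed constant $C_1$ and all large $K$, some selected component $i$ satisfies
\begin{equation}\label{eq:flat}
\beta\,\E_\beta\|\nabla u^i\|^2\le\Theta^{-C_1}K^2.
\end{equation}

Let $m_*\asymp\Theta^{C_2}$ be dyadic, with $C_2$ to be chosen, and put $\beta_*:=K/\sigma(r/m_*,2H)$. Thus $\beta_*/\beta=2^{-\kappa}m_*^{(d-\alpha)/2}$. Tile $Q$ by $m_*^d$ equal cubes and impose $\|\varphi\|_\infty\le2H$ on the skeleton. By Lemma~\ref{lem:reg}, \eqref{eq:restrict} and~\eqref{eq:tile},
\[
\Gamma_F(\beta_*)\le\log2+(K^2+1)m_*^d\le(1+\gamma)\beta_*^2\sigma^2,\qquad1+\gamma:=(1+2K^{-2})4^\kappa m_*^\alpha .
\]
Let $B$ act as $\frac12AP_j$ on the selected components and as zero on the others. Then $(\psi,B\psi)=\frac12\sum_i\|\nabla u^i\|^2$, where the sum is over selected $i$. By~\eqref{eq:det} and the bound $\tr P_j\le C(r/\ell_0)^d$,
\begin{equation}\label{eq:above}
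\Psi(B,\beta_*)\le\E F+(1+\gamma)\beta_*\sigma^2+Ck(r/\ell_0)^d/\beta_*.
\end{equation}

For a lower bound, let $0<\varepsilon<1$ and $\beta_\varepsilon:=\beta+\varepsilon(\beta_*-\beta)$. Joint convexity and Jensen's inequality give
\[
(1-\varepsilon)\Psi(0,\beta)+\varepsilon\Psi(B,\beta_*)\ge\Psi(\varepsilon B,\beta_\varepsilon)\ge\Psi(0,\beta_\varepsilon)+\tfrac\varepsilon2\E_{\beta_\varepsilon}(\psi,B\psi).
\]
Our assumption says that $\Psi(0,\beta)>\E F+\beta\sigma^2$. By convexity, the slope of $\Psi(0,\cdot)$ exceeds $\sigma^2$ to the right of $\beta$. Letting $\varepsilon\downarrow0$, we obtain
\[
\Psi(B,\beta_*)\ge\E F+\beta_*\sigma^2+\tfrac12\E_\beta(\psi,B\psi).
\]
Comparing with~\eqref{eq:above}, and using $(r/\ell_0)^d\le\Theta^CK^2$, we find a selected $i$ with
\[
\beta\,\E_\beta\|\nabla u^i\|^2\le K^2\Big(\frac{4\gamma}k\cdot\frac{\beta_*}\beta+\Theta^C\frac\beta{\beta_*}\Big).
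\]
Choose $C_2$ so that the second term in parentheses is at most $\frac12\Theta^{-C_1}$. In case (I), $\gamma\le K^{-1/4}$ for large $K$, while $\Theta$ and $\beta_*/\beta$ are at most fixed powers of $\log K$. In case (II), $\Theta$, $\gamma$ and $\beta_*/\beta$ are at most fixed powers of $K$, while $k=\lfloor K^{\log K}\rfloor$. In both cases the first term is also at most $\frac12\Theta^{-C_1}$ for large $K$. This proves~\eqref{eq:flat}.

\medskip\noindent\emph{Step 2: this component lies in one of few tubes.}
For a closed block $T\subset R$, let $T^*$ be the concentric cube of side $3\ell_1$, and let $\bar u_T$ be the mean of $u^i$ on $T^*$. For $x\in T$, the kernel $f_j(A)(x,\cdot)$ is supported in $T^*$, sums to $f_j(0)=1$, and has squared norm $P_j(x,x)\le C\ell_0^{-d}$. Since $P_j\psi=f_j(A)u$, the Cauchy--Schwarz and Poincar\'e inequalities give
\[
|P_j\psi^i(x)-\bar u_T|^2\le C\ell_0^{-d}\ell_1^2\|\nabla u^i\|^2_{T^*}\le\Theta^Cw^2\,\beta\|\nabla u^i\|_{T^*}^2 .
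\]
Call $T$ \emph{bad} if the right side exceeds $(w/4)^2$, and \emph{good} otherwise. Take $C_1$ large. By~\eqref{eq:flat} and Markov's inequality, with $\P_\beta$-probability at least $0.9$ there are at most $\delta m_1^d$ bad blocks.

Suppose that this event and~\eqref{eq:reg} both occur. Use Lemma~\ref{lem:entropy} to approximate $g^i$ on $R$ by some $g_0$, with accuracy $w/4$. For each good block, round $\bar u_T$ to a number $c_T\in\frac w4\Z$; then $|c_T|\le2Kh$. We obtain
\begin{equation}\label{eq:tube}
|\varphi^i-g_0-c_T|\le w\qquad\text{on each good block }T.
\end{equation}
The \emph{data} consist of $g_0$, the set of good blocks and the numbers $c_T$. The logarithm of the number of possible data is at most
\begin{equation}\label{eq:count}
Cm_2^{d-1}\log^d(4H/w)+Cm_1^d\log K\le CK^{3/2}\log^2K+CK^2/\log K=o(K^2).
\end{equation}

Fix data which can occur. Number the cells in the good blocks by $q=1,\dots,N$, so that $N\le m^d$. In each of these cells, call the concentric open cube of side $(1-2\delta)\ell$ the \emph{core}, and call the remainder the \emph{collar}. We tile $Q$ as follows:
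\begin{itemize}
\item the cores are tiles;
\item the collars are tiled by cubes of side $\delta\ell$;
\item the bad blocks are tiled by cells;
\item the region outside $R$ is tiled by cubes of side $r/m_2$.
\end{itemize}
For $S\subset[N]:=\{1,\dots,N\}$, let $F^S$ be the maximum under these constraints: $\|\varphi\|_\infty\le2H$ on the skeleton; \eqref{eq:tube} on the part of the skeleton in good blocks; and \eqref{eq:tube} in the cores indexed by $S$.

Let $\omega_q$ be the disorder in the $q$th core, and let $\overline F^S(\omega_1,\dots,\omega_N)$ be the average of $F^S$ over all the remaining disorder. By~\eqref{eq:tile} and~\eqref{eq:small}, the cost of this averaging is at most
\[
C\delta^{1-\alpha}m^d+C\delta m^d+CK^2m_2^{\alpha-1}=o(K^2),
\]
where the three terms come from the collars, the bad blocks and the outer region. In view of~\eqref{eq:restrict} and~\eqref{eq:count}, it remains to prove that
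\begin{equation}\label{eq:goal}
\Phi_0:=\frac1\beta\log\E e^{\beta\overline F^{[N]}}\le\E F+\frac{C\delta N}\beta .
\end{equation}

\medskip\noindent\emph{Step 3: the untilted system imitates the tilted one.}
Let $\pi_q$ be the product over the coordinates of trapezoidal functions which equal $1$ on the $q$th core, vanish outside the open cell, and are linear in between. It is harmonic inside every tile. So $\Delta\pi_q$ is supported on the skeleton, within the closed cell, and
\[
\|\nabla\pi_q\|^2+\|\Delta\pi_q\|_1\le C\ell^{d-2}/\delta.
\]
Since $g_0+c_T$ is harmonic, every surface allowed in $F^S$ satisfies $|(\nabla\varphi^i,\nabla\pi_q)|\le w\|\Delta\pi_q\|_1$.

For an integer $z\ge0$, put $(\omega_q^z)_{v,t}:=(\omega_q)_{v,t+4wze_i}$. Given integers $z_q\ge0$, let $s:=4w\sum_qz_q\pi_qe_i$. Adding $s$ to a maximizer for $F^S(\eta^{-s})$ produces a competitor for $F(\eta)$. The gradients $\nabla\pi_q$ have disjoint supports, so the elastic energy increases by at most
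\[
Cw^2\ell^{d-2}\delta^{-1}\sum_q z_q^2\le C\delta^5\beta^{-1}\sum_q z_q^2.
\]
Averaging over the disorder outside the cores gives
\begin{equation}\label{eq:select}
\E[F\mid\omega_1,\dots,\omega_N]\ge\overline F^S(\omega_1^{z_1},\dots,\omega_N^{z_N})-\frac{C\delta^5}\beta\sum_qz_q^2 .
\end{equation}
Almost surely this holds for all $S$ and $(z_q)$ at once, so we may choose them depending on the $\omega_q$.

We make the choices one cell at a time. Once $S_q:=S\cap[q]$ and $z_1,\dots,z_q$ have been chosen, put
\[
\Phi_q:=\frac1\beta\log\E_{>q}\exp\Big(\beta\,\overline F^{S_q\cup\{q+1,\dots,N\}}(\omega_1^{z_1},\dots,\omega_q^{z_q},\omega_{q+1},\dots,\omega_N)\Big),
\]
where $\E_{>q}$ averages over $\omega_{q+1},\dots,\omega_N$. Condition on $\omega_1,\dots,\omega_{q-1}$. Let $X(\omega_q)$ and $X^*(\omega_q)$ be the values of $\Phi_q$ for $z_q=0$, when $q\in S$ and when $q\notin S$ respectively. Then $X\le X^*$ and $\E e^{\beta X}=e^{\beta\Phi_{q-1}}$. We claim that
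\begin{equation}\label{eq:Xstar}
\E e^{2\beta X^*}\le Ce^{2\beta\E X^*}.
\end{equation}
If $q\notin S$, then $F^S$ is conditionally a $2H$-model on the $q$th core. Put $D:=\overline F^S-\E_{\omega_q}\overline F^S$. Corollary~\ref{cor:any} and Jensen's inequality give $\E_{\omega_q}e^{2\beta D}\le C$. We can write $X^*=x+\beta^{-1}\log\int e^{\beta D}d\mu$, where the number $x$ and the probability measure $\mu$ on $(\omega_{q+1},\dots,\omega_N)$ do not depend on $\omega_q$. By Jensen's inequality, $\E X^*\ge x$ and $\E e^{2\beta X^*}\le Ce^{2\beta x}$. This proves~\eqref{eq:Xstar}.

Choose $x_*$ with $\P(X>x_*)\le\delta^2\le\P(X\ge x_*)$. By the Cauchy--Schwarz inequality and~\eqref{eq:Xstar},
\[
e^{\beta\Phi_{q-1}}\le e^{\beta x_*}+C\delta e^{\beta\E X^*},\qquad\text{so}\qquad\max\{x_*,\E X^*\}\ge\Phi_{q-1}-C\delta/\beta.
\]
If $\E X^*\ge x_*$, take $q\notin S$ and $z_q=0$. Otherwise take $q\in S$, and let $z_q$ be the least $z\ge0$ with $X(\omega_q^z)\ge x_*$.

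The function $X$ depends only on the disorder in the tube~\eqref{eq:tube}. The translates of this tube by multiples of $4we_i$ are at distance at least $2w\ge2$ from one another. Hence the variables $X(\omega_q^z)$, $z\ge0$, are independent and identically distributed, and $\E z_q^2\le2\delta^{-4}$. In either case,
\[
\E\big[\Phi_q-C\delta^5\beta^{-1}z_q^2\ \big|\ \omega_1,\dots,\omega_{q-1}\big]\ge\Phi_{q-1}-C'\delta/\beta .
\]
Sum over $q$. Since $\Phi_N$ is the first term on the right of~\eqref{eq:select}, we obtain~\eqref{eq:goal}. Together with~\eqref{eq:small}, this gives $\Gamma_F(\beta)=o(K^2)$ and completes the proof of Proposition~\ref{prop:main}.\qed

\subsubsection{Proof of Theorem~\ref{thm:low}}
Fix $K$ as in Proposition~\ref{prop:main}. Let $F=-\GE^L$ and $r=2L+2$, and let $H$ solve $H=Kh(r,H)$. Up to factors independent of $L$, we have $H=r^\xi$ and $\sigma=r^{2\xi+d-2}$, where
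\[
\xi=\frac{4-d-\alpha}{4-2\kappa}.
\]
Corollary~\ref{cor:any} and Lemma~\ref{lem:convex} give $\Gamma_F(\pm1/\sigma)\le C$, which yields the energy estimate. For any event $E$, the Cauchy--Schwarz inequality gives
\[
\P(E)^2\le\P_{1/\sigma}(E)\,e^{\Gamma_F(1/\sigma)+\Gamma_F(-1/\sigma)}.
\]
So Lemma~\ref{lem:reg} gives the height estimate for the selected components. As the selection was arbitrary, it holds for all components.

In case (I), $\xi=\frac{4-d-2\kappa}{4-2\kappa}<\frac{4-d}4$, and this value is available for every $n$. In case (II), $\xi$ is arbitrarily close to $\frac{3-d}4$ when $\alpha$ is close to $1$ and $K$ is large, and this value is available for all $n\ge K^{\log K}$. The theorem follows.\qed

\section{Delocalization}\label{sec:deloc}

\begin{proof}[Proof of Theorem~\ref{thm:down}]
Write $\Lambda=\Lambda_L$, $\varphi=\varphi^L$, $F=-\GE^L$ and $p_v:=\P(\|\varphi_v\|\le h)$. Let $G:=A^{-1}$ act on scalar functions. Constants may depend on $n$ and $b$.

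\smallskip\noindent\emph{A response inequality.}
For each $v$, take a smooth compactly supported $\zeta_v$ with $\int\zeta_v^2=1$. Put $Z_v:=-W_v(\zeta_v)$ and $u_v(t):=\int\zeta_v(y)b(y-t)\,dy$. The $Z_v$ are independent standard Gaussians. Replacing $Z$ by $Z+z$ adds $\lambda\sum_vz_vu_v(\varphi_v)$ to the bracket in~\eqref{eq:model}. Let $\Phi(z)$ be the expectation of the resulting maximum.

The function $\Phi$ is smooth. Its Hessian $X$ at $0$ is given by $X_{xv}=\E[Z_x\,\partial_{Z_v}F]$, and $|\partial_{Z_v}F|\le\lambda\sup|u_v|$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_{x,v}X_{xv}^2\le\lambda^2\sum_v\sup|u_v|^2 .
\end{equation}

Put $m_v(t):=\E u_v(\varphi_v+te_1)$ and $D:=\operatorname{diag}(m_v'(0))$. For a scalar function $s$ supported in $\Lambda$, use the competitor $\varphi+se_1$ in the disorder $\eta^{se_1}$. This gives
\[
\Phi(z)\ge\Phi(0)+\lambda\sum_vz_vm_v(s_v)-\E(\varphi^1,As)-\tfrac12(s,As).
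\]
Add the inequalities for $\varepsilon(z,s)$ and $-\varepsilon(z,s)$, divide by $\varepsilon^2$, and let $\varepsilon\to0$. We get $(z,Xz)\ge2\lambda(z,Ds)-(s,As)$. The choice $s=\lambda GDz$ shows that $X\succeq\lambda^2DGD\succeq0$. The Hilbert--Schmidt norm is monotone on positive semidefinite matrices, so~\eqref{eq:bessel} yields
\begin{equation}\label{eq:response}
\lambda^2\sum_{x,v}D_{xx}^2G_{xv}^2D_{vv}^2\le\sum_v\sup|u_v|^2 .
\end{equation}

\smallskip\noindent\emph{Choice of the test functions.}
Fix a smooth $0\le\vartheta\le1$ which equals $1$ on the ball of radius $2$ and vanishes outside the ball of radius $3$. Let $\zeta$ be $\vartheta(\cdot/h)$ normalized in $L^2$, and let $u$ be the corresponding function. Since $h\ge1$, we have $0\le u\le Ch^{-n/2}$. Also $u\ge ch^{-n/2}$ on the ball of radius $h$, and $u=0$ outside the ball of radius $4h$. Therefore $M_v(t):=\E u(\varphi_v+te_1)\ge0$ satisfies
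\[
M_v(0)\ge cp_vh^{-n/2},\qquad\int_\R M_v\le Ch^{1-n/2}.
\]
Since $\sup|M_v'|\int M_v\ge M_v(0)^2$, there is $t_v$ with $|M_v'(t_v)|\ge cp_v^2h^{-1-n/2}$. Take $\zeta_v:=\zeta(\cdot+t_ve_1)$, so that $D_{vv}=M_v'(t_v)$. Then~\eqref{eq:response} becomes
\begin{equation}\label{eq:pGp}
\sum_{x,v}p_x^4\,G_{xv}^2\,p_v^4\le C|\Lambda|\,h^{4+n}/\lambda^2.
\end{equation}

\smallskip\noindent\emph{Summing over scales.}
We may assume that $L$ is large. Let $I$ be the set of sites at distance at least $\sqrt L$ from $\Lambda^c$. In four dimensions, $G_{xv}\ge c(1+|x-v|)^{-2}$ for $x,v\in I$ with $|x-v|\le c\sqrt L$; see~\cite[Chapter 4]{LL}. Hence, for $x,v\in I$,
\[
G_{xv}^2\ge c\sum_{j:\,1\le2^j\le c\sqrt L}2^{-4j}\,\one\{x,v\text{ lie in the same box of the grid }2^j\Z^4\}.
\]
At most $C2^{-4j}|\Lambda|$ of these boxes meet $\Lambda$. By the Cauchy--Schwarz and Jensen inequalities, each $j$ therefore contributes at least
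\[
\frac c{|\Lambda|}\Big(\sum_{v\in I}p_v^4\Big)^2\ge c|\Lambda|\Big(\frac1{|\Lambda|}\sum_{v\in I}p_v\Big)^8
\]
to the left side of~\eqref{eq:pGp}. There are at least $c\log L$ values of $j$, and $|\Lambda\setminus I|\le C|\Lambda|/\sqrt L$. The theorem follows.
\end{proof}

\section{Open questions}\label{sec:open}

\subsection{The exact exponents}
We do not determine the exponents for any fixed $n$. The saving in Theorem~\ref{thm:low} is very small when $n$ is small. For $d=4$ and $n=1$ we confine the power of $\log L$ to $[0.2,0.25]$, while the prediction of~\cite{EN} is $0.2083\ldots$.

\subsection{Large codimension when $d=2$}
We expect that $\xi(2,n)\to0$. Our induction stops at $1/4$ because it controls the energy of a whole cube. The boundary layer of the cube contributes fluctuations of order $r^{(d-1)/2}$, so this obstruction cannot be removed within Proposition~\ref{prop:main}.

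\subsection{Pointwise bounds and other disorders}
Theorems~\ref{thm:up} and~\ref{thm:down} concern typical vertices, and Theorem~\ref{thm:low} does not record the decay of the heights near the boundary. The upper bounds of~\cite{DEHP} are pointwise, and they also apply to non-Gaussian disorders. It would be interesting to extend our bounds in both directions.

\appendix
\section{Estimates for the discrete Laplacian}

Let $d\le3$, let $Q$ be a cube of side $r\ge2$, and let $2^J\le r<2^{J+1}$. Define
\[
f_j(\mu):=\Big(\frac{\sin(2^j\theta)}{2^j\sin\theta}\Big)^2\qquad\text{where }\mu=4d\sin^2\theta .
\]
This is a polynomial in $\mu$ of degree $2^j-1$, with $f_j(0)=1$ and $f_0\equiv1$. Put $P_j:=f_j(A)^2$ for $j\le J$, $P_{J+1}:=0$, and $s_{j,x}:=A^{-1}(P_j-P_{j+1})\one_{\{x\}}$.

\begin{lemma}\label{lem:filter}
For $j\le J$ and $x,y\in Q$, we have $0\preceq P_j\preceq I$ and
\[
P_j(x,x)\le C2^{-jd},\qquad\|\nabla s_{j,x}\|^2\le C2^{j(2-d)},\qquad\|\nabla(s_{j,x}-s_{j,y})\|^2\le C2^{-jd}|x-y|^2.
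\]
If $j<J$, then $s_{j,x}$ is supported within distance $2^{j+2}$ of $x$.
\end{lemma}

\begin{proof}
For $j<J$, the operator $A^{-1}(P_j-P_{j+1})$ is a polynomial in $A$ of degree less than $2^{j+2}$. This gives the claim on the support.

The normalized eigenfunctions of $A$ are products of sines. They satisfy $\phi(x)^2\le Cr^{-d}$ and $|\phi(x)-\phi(y)|^2\le Cr^{-d}\mu|x-y|^2$, where $\mu$ is the eigenvalue. All eigenvalues lie in $[cr^{-2},4d]$, and at most $Cr^dt^{d/2}$ of them are below $t$. On the spectrum,
\[
0\le P_j\le\min\{1,C(4^j\mu)^{-2}\},\qquad|P_j-P_{j+1}|\le C\min\{4^j\mu,(4^j\mu)^{-2}\}.
\]
Expand each quantity in the eigenbasis and group together the eigenvalues with $4^j\mu\asymp4^l$, $l\in\Z$. The three quantities are then at most their stated bounds multiplied, respectively, by
\[
\sum_l\min\{1,4^{-2l}\}2^{ld},\qquad\sum_l\min\{4^{2l},4^{-4l}\}2^{l(d-2)},\qquad\sum_l\min\{4^{2l},4^{-4l}\}2^{ld}.
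\]
All three sums converge.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $m\ge4$ and $0<w\le H/2$. There is a family of at most $\exp(Cm^{d-1}\log^d(H/w))$ harmonic functions with the following property. Every real harmonic function on $\overline Q$ bounded by $H$ is within $w$ of some member of the family, on all sites at distance at least $r/m$ from $\partial Q$.
\end{lemma}

\begin{proof}
Put $p:=\lceil\log_2(2H/w)\rceil$ and $\rho:=\lfloor r/(mp)\rfloor$. If $\rho=0$, round the $Cr^{d-1}\le C(mp)^{d-1}$ boundary values to multiples of $w$ and use the maximum principle.

Otherwise, let $Q_l$ be the concentric closed cube at distance $l\rho$ from $\partial Q$. Consider a class of harmonic functions with diameter at most $D$ on $Q_{l-1}$. By the gradient estimate~\cite[Section 6.3]{LL}, their differences from a fixed member of the class are $CD/\rho$-Lipschitz on $Q_l$. Record these differences, with accuracy $D/8$, on a $c\rho$-net of the boundary of $Q_l$. By the maximum principle, this splits the class into at most $\exp(C(mp)^{d-1})$ classes of diameter at most $D/2$ on $Q_l$. Start from $D=2H$, repeat $p$ times, and keep one member of each final class.
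\end{proof}

\end{document}
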